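# Diffusion of a subluminal quantum particle in a thermal radiation field: fixed mass and all dimensions $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the model of De Roeck and Fröhlich: a lattice particle with an internal degree of freedom, coupled with strength $\lambda$ to relativistic bosons at positive temperature. Diffusion was known for $d\ge4$ and mass of order $\lambda^{-2}$. We prove it for every $d\ge2$ and for mass independent of $\lambda$, provided that the particle is slower than the bosons. We also identify the diffusion matrix to leading order in $\lambda$.

## 1. Introduction

### 1.1 The model

The particle space is $\ell^2(\mathbb Z^d)\otimes\mathscr S$, with $2\le\dim\mathscr S<\infty$. The formal Hamiltonian is
$$
\kappa\,\varepsilon(P)+Y+\int |q|\,a_q^*a_q\,dq+\lambda W\int\big(\phi(|q|)e^{iq\cdot X}a_q+\text{h.c.}\big)\,dq .
$$
Here $X,P$ are position and lattice momentum, $Y,W$ are Hermitian matrices on $\mathscr S$, and $\kappa\in(0,1]$ is an inverse mass.

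Initially the particle has density matrix $\rho$, and the field is in equilibrium at inverse temperature $\beta\in(0,\infty)$. Let $\rho_t$ be the reduced density matrix at time $t$, and let $X_t$ have law $\operatorname{Tr}_{\mathscr S}\rho_t(x,x)$. The field enters only through its two-point function
$$
\int_{\mathbb R}d\omega\int_{S^{d-1}}d\sigma\,J(\omega)e^{i\omega(\sigma\cdot x-t)},\qquad J(\omega)=\frac{|\omega|^{d-1}|\phi(|\omega|)|^2}{|1-e^{-\beta\omega}|}.
$$
Note that $J(-\omega)=e^{-\beta\omega}J(\omega)$.

### 1.2 Previous results

De Roeck and Fröhlich [DF] proved the central limit theorem for $X_t$, with convergence of moments, for $d\ge4$, $\kappa\sim\lambda^2$ and analytic $J$ with $J(0)=0$.

De Roeck and Kupiainen [DK] removed the analyticity assumption, still with $\kappa\sim\lambda^2$. They need field correlations that decay faster than $t^{-5/4}$, uniformly in $x$. This allows optical phonons in $d=3$, but linear dispersion again requires $d\ge4$. They single out two open problems: linear dispersion in $d=3$, and the "much more difficult" problem of relaxing the large mass assumption.

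For mass of order one, diffusion is known when each lattice site has its own independent reservoir [DFP]. For a common phonon field, Erdős [E] derived the Boltzmann equation on times of order $\lambda^{-2}$. I know of no earlier solution of either problem in [DK].

### 1.3 The result

We make three assumptions.

**(A1)** The function $\varepsilon\in C^\infty(\mathbb T^d)$ is real and even, $\upsilon\cdot\nabla\varepsilon\not\equiv0$ for all $\upsilon\neq0$, and $v:=\max|\nabla\varepsilon|<1$.

**(A2)** $J=|g|^2$, where $g$ and $\tilde g:=e^{-\beta\omega/2}g$ belong to every Sobolev space $H^m(\mathbb R)$.

**(A3)** $Y$ has simple spectrum. For eigenvalues $e\ne e'$, let $I_{e'e}$ be the closed interval with endpoints $(e-e')/(1\pm v)$. Call $\{e,e'\}$ an *edge* if $W_{e'e}\ne0$ and $J>0$ on $I_{e'e}$. The resulting graph is connected.

Put $E(k,e)=\kappa\varepsilon(k)+e$ and
$$
\mathcal E_{e'e}(k;\omega,\sigma)=\omega+E(k-\omega\sigma,e')-E(k,e).
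$$
Since $\partial_\omega\mathcal E\ge1-v$, this function has exactly one zero in $\omega$. For $e\neq e'$ the zero lies in $I_{e'e}$.

The *Boltzmann process* $(k_t,e_t)$ jumps from $(k,e)$ to $(k-\omega\sigma,e')$ at rate $2\pi|W_{e'e}|^2J(\omega)\,\delta(\mathcal E_{e'e})\,d\omega\, d\sigma$. It is reversible for the weight $e^{-\beta E}$. For the stationary process, define
$$
\upsilon\cdot D_B(\kappa)\upsilon=2\int_0^\infty\mathbb E\big[\upsilon\cdot\nabla\varepsilon(k_0)\;\upsilon\cdot\nabla\varepsilon(k_t)\big]dt .
$$

**Theorem.** *Let $d\ge2$ and assume (A1)–(A3). There is $\lambda_0>0$ such that, for all $0<|\lambda|<\lambda_0$ and all $0<\kappa\le1$, there is a real positive definite matrix $D=D(\lambda,\kappa)$ with the following properties.*

*(a) For every density matrix $\rho$, $X_t/\sqrt t$ converges in law to the centred Gaussian with covariance $D$.*

*(b) For every $\kappa_0\in[0,1]$, the matrix $D_B(\kappa_0)$ is finite and positive definite, and $\lambda^2\kappa^{-2}D\to D_B(\kappa_0)$ as $(\lambda,\kappa)\to(0,\kappa_0)$.*

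*(c) If $\int e^{2b\omega}J(\omega)d\omega<\infty$ for some $b>0$ and $X_0$ has all moments, then all moments converge in (a).*

*(d) For every $\rho$ and every bounded matrix-valued function $f$, $\lim_{t\to\infty}\operatorname{Tr}\rho_tf(P)$ exists and is independent of $\rho$. Up to $O(\lambda)$, it is the average of $f$ for the weight $e^{-\beta(\kappa\varepsilon(k)+Y)}$.*

Fixed mass is the case $\kappa=1$. For example, the theorem covers $d=3$, $\phi=|q|^{-1/2}e^{-|q|^2}$, Pauli matrices $Y=\sigma_z$ and $W=\sigma_x$, and $\varepsilon=m^{-1}\sum_i(1-\cos k_i)$ with any $m>\sqrt3$.

Taking $\kappa\sim\lambda^2$ recovers the central limit theorem of [DF] under their hypotheses (see the Appendix) and extends it to $d=2,3$. Part (c) uses an ultraviolet condition that [DF] does not need. We do not obtain the exponential rates of [DF], and we do not treat the other reservoirs of [DK].

### 1.4 Method

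We prove a Mourre estimate [Mo] for the Liouvillean. In the Liouvillean, the ket and the bra act as two particles at an arbitrary distance $x$. A boson emitted by one can be absorbed by the other much later, and this is what restricts the earlier expansions to $d\ge4$.

Our conjugate operator measures how long ago the earliest outgoing boson left *both* particles, minus the analogous quantity for incoming bosons. It has bounded commutators of all orders with the Liouvillean, and it increases up to errors $O(\lambda^2)$. Two correctors of golden-rule type, in the spirit of [BFSS, Me], make the increase strict. For large $x$, the corrector uses only bosons emitted nearly perpendicular to $x$.

## 2. The Liouvillean

We call the bosons photons and write $\langle t\rangle=(1+|t|^2)^{1/2}$. Throughout the proof, $0<|\lambda|\le1$ and $0\le\kappa\le1$.

### 2.1 The one-photon space

The thermal field is represented in the vacuum $\Omega$ of the Fock space over $L^2(\mathbb R\times S^{d-1})$, with energy $\omega$, momentum $q=\omega\sigma$ and form factor $g$ [AW, JP]. By Wick's theorem, only the joint spectral measure of $(\omega,q)$ in the vector $g$ matters. We use this freedom to split the field into channels.

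Fix $\gamma\in(0,1)$ with $4c_0:=1-(1+3\gamma)v>0$. Let $I\not\ni0$ be the union of the intervals $I_{e'e}$ over all ordered edges. Choose a finite smooth partition $\theta_0^2+\sum_{\alpha\ge1}\theta_\alpha^2=1$ on $\mathbb R\times S^{d-1}$, with $\theta_0=0$ on $I\times S^{d-1}$. For $\alpha\geq1$, let $\theta_\alpha$ be supported within distance $\delta_0\le\gamma/8$ of a point $(\omega_\alpha,\sigma_\alpha)\in I\times S^{d-1}$.

* Channel $0$ is $L^2(\mathbb R\times S^{d-1})$, with form factor $\theta_0g$.
* Channel $\alpha\ge1$ is $L^2(\mathbb R^d,dq)$, with form factor $g_\alpha(\omega\sigma)=|\omega|^{-(d-1)/2}\theta_\alpha g\in C_c^\infty$ and energy $\omega=\sigma_\alpha\cdot q+\nu_\alpha(q)$.

Here $\nu_\alpha$ is $\operatorname{sgn}(\omega_\alpha)|q|-\sigma_\alpha\cdot q$, multiplied by a smooth cutoff at scale $\delta_0$ that equals $1$ on $\operatorname{supp}g_\alpha$. It vanishes to second order at $\omega_\alpha\sigma_\alpha$. Writing $\nu_\alpha(q)=\int\hat\nu_\alpha(z)e^{-iq\cdot z}dz$, scaling gives $\int|z||\hat\nu_\alpha|=O(\delta_0)$. We fix $\delta_0$ so small that
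$$
2\int|z||\hat\nu_\alpha(z)|\,dz\le c_0 ,\tag{1}
$$
and set $\nu_0=0$. Let $\mathfrak h$ be the direct sum of the channels, $g\in\mathfrak h$ the total form factor, and $\tilde g=e^{-\beta\omega/2}g$. The spectral measure is unchanged.

We now pass to position space.

* In channel $\alpha\ge1$, $q=-i\nabla_y$ with $y\in\mathbb R^d$. We put $\sigma=\sigma_\alpha$, $s(y)=\sigma\cdot y$ and $y^\perp=y-s(y)\sigma$.
* In channel $0$, $\omega=-i\partial_s$ and $y=(s,\sigma)$. We put $s(y)=s$, $y^\perp=0$, $|y|=|s|$ and $y+z=(s+\sigma\cdot z,\sigma)$.

In every channel, $e^{-iq\cdot z}$ is translation by $z$, and $\omega=\sigma\cdot q+\nu(q)$.

### 2.2 Hamiltonian and Liouvillean

Let $\mathcal K=\ell^2(\mathbb Z^d)\otimes\mathcal B_2(\mathscr S)$ and $\mathcal H=\mathcal K\otimes\mathcal F(\mathfrak h)$, where $\mathcal B_2(\mathscr S)$ denotes matrices with the Hilbert–Schmidt norm. We identify $\mathcal K$ with the vacuum sector. Matrices act by left multiplication; a subscript $r$ denotes right multiplication. For $K:\mathcal K\to\mathcal K\otimes\mathfrak h$, put $\Phi(K)=a^*(K)+a(K)$.

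With $P^l=P$ and $P^r=P+d\Gamma(q)$, define
$$
\begin{aligned}
H&=\kappa\varepsilon(P^l)+Y+d\Gamma(\omega)+\lambda\Phi(G^l),&G^l&=We^{-iq\cdot X}g,\\
H'&=\kappa\varepsilon(P^r)+Y_r+\lambda\Phi(G^r),&G^r&=W_r\tilde g,\\
L&=H-H'=L^0+\lambda\Phi(G),&G&=G^l-G^r .
\end{aligned}
$$
Both $H$ and $L$ are essentially self-adjoint on the space $\mathcal D$ of finite-photon vectors in $D(d\Gamma(\omega))$. Indeed, a smooth cutoff at photon number $n$ has commutator $O(n^{-1/2})$ with them, which excludes deficiency vectors.

On each matrix column, $H$ generates the physical dynamics that defines $\rho_t$. On $\mathcal K$ we have $L^0=\operatorname{ad}Y$.

Vectors in $\mathcal H$ are functions of configurations $(x;y_1,\dots,y_n)$. Let $\mathcal R=1+|x|+\sum_j\langle y_j\rangle$. A vector is *rapid* if all the norms $\|\mathcal R^m\psi\|$ are finite. By (A2), $e^{-b\omega}g$ is rapid, uniformly for $0\le b\le\beta/2$.

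Let $\Xi_0=|0\rangle\otimes\mathbb 1\otimes\Omega$, and let $\xi_\beta\in\mathcal K$ be the unit vector with $\xi_\beta(k)\propto e^{-\beta(\kappa\varepsilon(k)+Y)/2}$. Put $\Delta_p=\kappa\varepsilon(P+p)-\kappa\varepsilon(P)$, and write $O(t)=e^{itH}Oe^{-itH}$. The next lemma adapts Araki's perturbation theory; compare [DJP].

**Lemma 1.** *We have $\Xi_0\in D(e^{-\beta H/2})$. The unit vector $\Xi\propto e^{-\beta H/2}\Xi_0$ satisfies $L\Xi=0$ and $\|\mathcal R^m(\Xi-\xi_\beta)\|\le C_m|\lambda|$. Moreover,*
$$
e^{ip\cdot X(t)}\Xi=e^{ip\cdot X}e^{it(L+\Delta_p)}\Xi,\qquad f(P)(t)\,\Xi=e^{itL}f(P)\Xi .\tag{2}
$$
*Under the hypothesis of (c), also $\Xi_0\in D(e^{bH})$.*

*Proof.* Expand $e^{-\beta H/2}\Xi_0$ in its Dyson series in $\lambda$. Expand the particle propagators in lattice steps, which have rapidly decreasing coefficients, and Wick order. Each contraction has the form $\langle g,e^{iq\cdot x-b\omega}g\rangle$, and each remaining operator has the form $a^*(e^{-iq\cdot x-b\omega}g)$, with $0\le b\le\beta/2$. At order $n$, the weight $\mathcal R^m$ costs a factor $C_m^n$. The weighted norm of the $n$th term is therefore at most
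$$
\frac{(C_m|\lambda|)^n}{n!}\sum_j\binom n{2j}(2j-1)!!\sqrt{(n-2j)!}\le\frac{(2C_m|\lambda|)^n}{\sqrt{n!}} .
$$

Suppose first that $\mathfrak h$ is cut off to $|\omega|\le\omega_0$. The unweighted form of this estimate shows that finite-photon vectors are entire for $H$, so the series equals $e^{-\beta H/2}\Xi_0$. As $\omega_0\to\infty$, the series converges in norm, while $H$ and $L$ converge in the strong resolvent sense. This proves the domain statement and the estimate. The argument for $e^{bH}$ is the same.

Since $e^{-\beta\omega/2}J$ is even, $\langle e^{it\omega}\tilde g,e^{-iq\cdot x}g\rangle$ is real. Hence $\Phi(\tilde g)(t)=\Phi(e^{it\omega}\tilde g)$. Also, $H$ commutes with right multiplications and with $e^{iz\cdot P^r}$ for $z\in\mathbb Z^d$. Thus, for imaginary $\zeta$,
$$
H'e^{-\zeta H}\Xi_0=e^{-\zeta H}\big(\kappa\varepsilon(P)+Y+\lambda Wa^*(e^{\zeta\omega}\tilde g)\big)\Xi_0 .
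$$
With the cutoff in place, continue analytically to $\zeta=\beta/2$. This gives $H'\Xi=H\Xi$. Removing the cutoff gives $L\Xi=0$.

Finally, consider the von Neumann algebra generated by right multiplications, the operators $e^{iz\cdot P^r}$, and the Weyl operators of the real multiples of $e^{it\omega}\tilde g$. It contains $e^{itH'}$ and is invariant under conjugation by $e^{itH}$. Its commutant contains $f(P)$. Trotter's formula therefore gives $e^{itL}f(P)e^{-itL}=f(P)(t)$.

Expanding in $\Delta_p$, we obtain $e^{it(H+\Delta_p)}e^{-itH}=e^{it(L+\Delta_p)}e^{-itL}$. Since $e^{-ip\cdot X}He^{ip\cdot X}=H+\Delta_p$, (2) follows. ∎

Reflection symmetry of $\varepsilon$ and of the spectral measure of $g$ gives $\langle\Xi,\nabla\varepsilon(P)\Xi\rangle=0$.

## 3. An abstract decay estimate

For self-adjoint $L,A$ and bounded $M$, we write $i[L,A]=M$ if
$$
e^{-i\tau A}Le^{i\tau A}=L+\int_0^\tau e^{-isA}Me^{isA}ds .
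$$
By Duhamel's formula, this is equivalent to $e^{itL}Ae^{-itL}=A+\int_0^te^{isL}Me^{-isL}ds$.

The next lemma is a variant of [JMP, HSS]. We include a proof because we need uniformity in $\mu$.

**Lemma 2.** *Let $M_1=i[L,A]$ and $M_{k+1}=i[M_k,A]$ be bounded, with $M_1\ge\mu>0$ and $\pm M_k\le C_kM_1$. Then, for $t,r\ge0$ and $m\geq 1$,*
$$
\|1(A\le\mu t/8-r)e^{-itL}\psi\|\le C(1+r+\mu t)^{-m}\|\langle A\rangle^m\psi\|,
$$
*where $C$ depends only on $m$ and the $C_k$. Consequently, $\|\langle A\rangle^{-m}e^{itL}\langle A\rangle^{-m}\|\le C\langle\mu t\rangle^{-m}$ for all real $t$.*

*Proof.* Put $L_b=L+\sum_{k=1}^m(-ib)^kM_k/k!$ and $U_b(t)=e^{-itL_b}$. For $0<b\le b_0$, with $b_0$ small, we have $\operatorname{Im}L_b\le-bM_1/2$. Differentiating $\|U_b(t)\psi\|^2$ gives
$$
\|U_b(t)\|\le e^{-b\mu t/2},\qquad\int_0^\infty e^{b\mu s/2}\|M_1^{1/2}U_b(s)\psi\|^2ds\le\frac2b\|\psi\|^2 .
$$
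The same bounds hold for $U_b^*$. Duhamel's formula gives, on $D(A)$,
$$
\partial_bU_b(t)=[U_b(t),A]+\frac{(-ib)^m}{m!}\int_0^tU_b(t-s)M_{m+1}U_b(s)\,ds .
$$

Take a unit vector $\psi'\in\operatorname{Ran}1(A\le\mu t/8-r)$. Set $\psi_b=\sum_{k<m}(-bA)^k\psi/k!$ and $f(b)=\langle e^{bA}\psi',U_b(t)\psi_b\rangle$. We have $\|(\partial_b+A)\psi_b\|\le b^{m-1}\|A^m\psi\|$. The bounds above and Cauchy–Schwarz then give
$$
|f'(b)|\le Cb^{m-1}e^{-b(r+\mu t/8)}\|\langle A\rangle^m\psi\|,\qquad|f(b_0)|\le Ce^{-b_0(r+\mu t/8)}\|\langle A\rangle^m\psi\| .
$$
Integrate over $(0,b_0)$. ∎

## 4. The conjugate operator

### 4.1 Definition

Let $\eta>0$ be small; it is fixed in Lemma 4. Define
$$
\tau_\pm(y)=\pm s(y)+\gamma\big(\eta^{-2}+|y^\perp|^2\big)^{1/2},\qquad u_\pm(x,y)=-\frac1\eta\log\big(e^{-\eta\tau_\pm(y-x)}+e^{-\eta\tau_\pm(y)}\big).
$$
Thus $u_\pm$ lies within $\eta^{-1}\log2$ of $\min\{\tau_\pm(y-x),\tau_\pm(y)\}$. Put
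$$
h(u)=\tfrac32\int_{-\infty}^{\eta u}(1+|t|)^{-4}dt\in(0,1),\qquad F(t)=\frac t{1+t}.
$$
Define the multiplication operators
$$
N_\pm(t)=\sum_jh\big(u_\pm(x,y_j)-t\big),\qquad T_\pm=\int_0^\infty F(N_\pm(t))\,dt,\qquad A_0=T_+-T_- .
$$
We also put $w=h(u_+)+h(u_-)$ and
$$
N=\sum_jw(x,y_j),\qquad\chi=(1+N)^{-1},\qquad Q_\pm=F(N_\pm(0)),\qquad Q=Q_++Q_-,
$$
$$
Z_\pm=Q_\pm+\lambda^2,\qquad Z=Q+\lambda^2 .
$$
Then $N\chi\le Q\le2N\chi$ and $0\le T_\pm\le C\mathcal R$. The operators $T_\pm,Q,N$ vanish on $\mathcal K$. Their negative powers are always taken on $\mathcal K^\perp$, where $Q_\pm^{-1}\le C\mathcal R^3$.

Let $\mathsf d=1+\min(|y|,|y-x|)$. Since $\max(\tau_+,\tau_-)\ge0$ everywhere, we have
$$
u_\pm\le C\mathsf d,\qquad w^{-1}\le C\mathsf d^3,\qquad w\ge c_R>0\ \text{ if }|x|\le R,\tag{3}
$$
$$
w\ge\tfrac1{16}\quad\text{if }\tau_+(y)\ge0\text{ and }\tau_-(y)\ge0 .\tag{4}
$$

A *move by $z$* is one of the translations $e^{-iz\cdot P^l}$ and $e^{-iz\cdot P^r}$, or the translation of a single photon by $z$. The first changes only the differences $y_j-x$, and the second leaves them fixed. Let $\nabla^l,\nabla^r$ be the gradients along these two translations. Then
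$$
\sigma\cdot\nabla_yu_\pm=\pm1,\qquad|\nabla^lu_\pm|+|\nabla^ru_\pm|\le1+\gamma,\qquad|\nabla^2u_\pm|\le C\eta .\tag{5}
$$

Let $t_j^\pm>0$ be the derivative of $T_\pm$ with respect to $u_\pm(x,y_j)$. Explicitly,
$$
t_j^\pm=\int_0^\infty F'(N_\pm(t))\,h'\big(u_\pm(x,y_j)-t\big)\,dt,\qquad\text{so that}\qquad\sum_jt_j^\pm=Q_\pm\le1 .\tag{6}
$$
A move by $z$ changes each $u_\pm$, and hence $T_\pm$, by at most $2|z|$. It changes $h$, $h'$ and $N_\pm(t)$ by a factor at most $(1+2\eta|z|)^4$. Hence it changes $t_j^\pm$ and $Q_\pm$ by a factor at most $(1+2\eta|z|)^{12}$. We call a function *temperate* if moves change it by a factor polynomially bounded in $z$.

Adding a photon at $y$ changes $T_\pm$ by at most $C\mathsf d$, and changes $\chi$ by a factor at most $3$.

### 4.2 Two classes of operators

Let $\mathfrak S$ be the $*$-algebra of families $S=S(\lambda,\kappa)$ such that, for each real $j$, the operator $\chi^jS\chi^{-j}$ and each of its iterated commutators with $A_0$ are bounded uniformly in $(\lambda,\kappa)$. Put
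$$
\mathfrak Z=Z^{1/2}\mathfrak SZ^{1/2}.
$$
Since $\lambda Z^{-1/2}$ and $Q^{1/2}Z^{-1/2}$ lie in $\mathfrak S$, the class $\mathfrak Z$ contains
$$
Q^{1/2}\mathfrak SQ^{1/2},\qquad \lambda\mathfrak SQ^{1/2},\qquad \lambda Q^{1/2}\mathfrak S,\qquad \lambda^2\mathfrak S .
$$
It is stable under commutation with $A_0$ and under multiplication by $\lambda\mathfrak S$. Its self-adjoint elements lie between $-CZ$ and $CZ$.

**Lemma 3.**

*(i) The class $\mathfrak S$ contains bounded multiplication operators, rank-one operators built from rapid vectors, and sums $\sum_ze^{-iz\cdot P^\iota}f_z$, where $\iota\in\{l,r\}$ and the multiplication operators $f_z$ have rapidly decreasing norms.*

*(ii) Let $\pi_j\ge0$ be temperate with $\sum_j\pi_j\le1$, and let $|f_{j,z}|\le C\langle z\rangle^C\pi_j$. Then $\sum_j\int\hat\nu(z)e^{-iz\cdot q_j}f_{j,z}\,dz\in\mathfrak S$.*

*(iii) For rapid $f\in\mathfrak h$, the operators $a(f)$ and $a(e^{-iq\cdot X}f)$ lie in $\mathfrak SN^{1/2}$.*

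*(iv) The commutators $[L^0,\chi]$ and $[e^{-iz\cdot P},\chi]$ lie in $Q^{1/2}\mathfrak S\chi$, the latter with polynomial bounds in $z$.*

*Proof.* Commuting with $A_0$ multiplies a kernel by the increment of $A_0$. Conjugating with $\chi^j$ multiplies it by a ratio of values of $\chi^j$. By §4.1, both operations only insert polynomial factors in $\langle z\rangle$, $\mathsf d$ or, for rank-one operators, $\mathcal R$. This gives (i).

In (ii), the form is bounded by $C\sum_j\|\pi_j^{1/2}\psi'\|\|\pi_j^{1/2}\psi\|\le C\|\psi'\|\|\psi\|$.

For (iii), use $\|a(f)\psi\|\le\sup_x\|w^{-1/2}f\|\,\|N^{1/2}\psi\|$ and (3).

For (iv), a move of photon $j$ changes $\chi$ by at most $C\langle z\rangle^C\chi^2w(x,y_j)$, so (ii) applies with $\pi_j=w(x,y_j)/N$. The other moves change $\chi$ by at most $C\langle z\rangle^C\chi^2N$. The transport term $d\Gamma(\sigma\cdot q)$ contributes a multiplication operator of size $O(\chi^2N)$. ∎

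### 4.3 Approximate monotonicity

**Lemma 4.** *For small $\eta$, the commutators $i[L,T_\pm]$ and $i[L,A_0]$ exist and lie in $\mathfrak Z$, and*
$$
\pm i[L,T_\pm]\ge c_0Z_\pm-C_0\lambda^2 .
$$

*Proof.* The functions $T_\pm$ are Lipschitz, so $e^{i\tau T_\pm}$ preserves $\mathcal D$ and we may compute on $\mathcal D$. We drop the index $\pm$ on $T$, $Q$, $u$, $t_j$ and $N(t)$.

*Transport.* By (5) and (6), $\pm i[d\Gamma(\sigma\cdot q),T]=Q$.

*Photon dispersion.* Moving photon $j$ by $z$ changes $T$ by at most $2|z|(1+2\eta|z|)^{12}t_j$. As in Lemma 3(ii),
$$
|\langle\psi,[d\Gamma(\nu),T]\psi\rangle|\le\max_\alpha\int2|z|(1+2\eta|z|)^{18}|\hat\nu_\alpha(z)|\,dz\;\langle\psi,Q\psi\rangle .
$$
By (1), the constant is at most $c_0+O(\eta)$.

*Particle motion.* We have $\nabla^\iota T=\sum_jt_j\nabla^\iota u(x,y_j)$. Hence $|\nabla^lT|+|\nabla^rT|\le(1+\gamma)Q$, and a move by $z$ changes $\nabla^\iota T$ and $Q$ by at most $C\eta\langle z\rangle^{13}Q$. Expanding $\varepsilon$ in its Fourier series gives
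$$
i[\varepsilon(P^\iota),T]=\nabla\varepsilon(P^\iota)\cdot\nabla^\iota T+Q^{1/2}O(\eta)Q^{1/2}.
$$
Put $V_\iota=|\nabla^\iota T|+\gamma Q$. A move changes $V_\iota$ by a factor at most $1+C\eta\langle z\rangle^{13}$, so
$$
V_\iota^{-1/2}\nabla\varepsilon(P^\iota)V_\iota^{1/2}=\nabla\varepsilon(P^\iota)+O(\eta).
$$
The row operator $\nabla\varepsilon(P^\iota)$ has norm $v$, and the column $\nabla^\iota T/V_\iota$ has norm at most $1$. Therefore $i[\varepsilon(P^\iota),T]$ lies between $\pm(v+O(\eta))V_\iota$.

Since $V_l+V_r\le(1+3\gamma)Q$, we can now fix $\eta$ so that $\pm i[L^0,T]\ge2c_0Q$. Lemma 3(i) and (ii), with $\pi_j=t_j/Q$, also give $[L^0,T]\in Q^{1/2}\mathfrak SQ^{1/2}$.

*Interaction.* Put $h_t(y)=h(u(x,y)-t)$. Adding a photon $y$ to a configuration $\mathbf c$ increases $T$ by
$$
\int_0^\infty\frac{h_t(y)\,dt}{(1+N(t;\mathbf c))(1+N(t;\mathbf c\cup y))}.
$$
Apply Cauchy–Schwarz in $y$ for each fixed $t$. This gives
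$$
\|[a(G),T]\psi\|\le\int_0^\infty\sup_x\Big(\int\|G(x,y)\|^2h_t(y)\,dy\Big)^{1/2}\|F(N(t))^{1/2}\psi\|\,dt\le C\|Q^{1/2}\psi\| .
$$
The last step uses $F(N(t))\le Q$ and $h_t\le C\mathsf d^4\langle t\rangle^{-3}$. The bound survives the insertion of any power of $\mathsf d$, so $[a(G),T]\in\mathfrak SQ^{1/2}$.

Finally, $C|\lambda|\|\psi\|\|Q^{1/2}\psi\|\le c_0\|Q^{1/2}\psi\|^2+C'\lambda^2\|\psi\|^2$. ∎

## 5. The correctors

### 5.1 Large separation

**Lemma 5.** *For every $\delta>0$ there are $R$ and a self-adjoint $B_1\in\lambda\mathfrak S$ such that $i[L,B_1]\in\mathfrak Z$ and, for small $\lambda$,*
$$
i[L,B_1]\ge\lambda^2\big(1-1_{|X|\le3R}\big)-\delta Z .
$$

*Proof.* We choose a large parameter $\ell$, then $R$ large, and then $\lambda$ small. Sums over $\alpha$ run over $\alpha\ge1$.

**Construction.** Take smooth functions $\Theta_\alpha$ of $x/R$, with values in $[0,1]$ and gradients $O(1/R)$, such that:

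* $\Theta_\alpha=1$ if $|x|\ge2R$ and $|\sigma_\alpha\cdot x|\le\gamma|x|/4$;
* $\Theta_\alpha=0$ if $|x|\le R$ or $|\sigma_\alpha\cdot x|\ge\gamma|x|/2$.

Likewise, let $\Theta_0=1$ for $|x|\le2R$ and $\Theta_0=0$ for $|x|\ge3R$.

Let $\varphi_\ell(t)=\ell\varphi(\ell t)$, where $0\le\varphi\in C_c^\infty$ has integral one. Define creation kernels in channel $\alpha$ by
$$
K_\alpha=e^{-iq\cdot X}k_\alpha(q,P),\qquad k_\alpha(q,k)_{e'e}=W_{e'e}\,g_\alpha(q)\,\varphi_\ell(\mathcal E_{e'e}).
$$
Define $K_\alpha'$ in the same way, with $\mathcal E\varphi_\ell(\mathcal E)$ in place of $\varphi_\ell(\mathcal E)$. Since $a(K_\alpha)$ commutes with $\varepsilon(P^r)$ and $Y_r$, we have $[L^0,a(K_\alpha)]=-a(K_\alpha')$. Since $\partial_\omega\mathcal E\ge1-v$, we have $\|K_\alpha'\|^2\le C/\ell$.

Put $K=\sum\Theta_\alpha(X)K_\alpha$ and $K'=\sum\Theta_\alpha(X)K'_\alpha$. Fourier expansion in $k$ and Lemma 3 show that $a(K_\alpha)$, $a(K)$ and $a(K')$ lie in $\mathfrak SN^{1/2}$.

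The operator $K_\alpha^*G^l$ is a smooth matrix function of $P$. Its diagonal part is
$$
j_\alpha(k,e)=\sum_{e'}|W_{e'e}|^2\int\theta_\alpha^2J\,\varphi_\ell(\mathcal E_{e'e})\,d\omega\,d\sigma\ge0 .
$$
Because $Y$ has simple spectrum, there is a smooth matrix function $S_\alpha(P)$ with $K_\alpha^*G^l+i[Y,S_\alpha]=j_\alpha$. Put $S=\sum S_\alpha\Theta_\alpha$.

For $|x|\ge2R$, the sum $\sum\Theta_\alpha(x)\theta_\alpha^2$ equals $1-\theta_0^2$ on the belt $|\sigma\cdot x|\le\gamma|x|/8$. This belt has positive measure because $d\ge2$. By (A3), there is $j_*>0$, independent of $R$, $\kappa$ and large $\ell$, such that
$$
\sum j_\alpha(k,e)\Theta_\alpha(x)\ge j_*(1-\Theta_0(x)).
$$
Insert a fine smooth partition $\sum_if_i(P)^2=1$, freeze $j_\alpha$ on each piece, and use $[f_i(P),\Theta_\alpha]=O(1/R)$. This gives
$$
\operatorname{Re}\sum j_\alpha\Theta_\alpha\ge j_*(1-\Theta_0)-o(1)\qquad(R\to\infty).\tag{7}
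$$

We set
$$
B=i\lambda\chi a(K)+\lambda^2\chi S,\qquad B_1=(B+B^*)/(2j_*).
$$

**The commutator.** We use $\chi^{1/2}\mathfrak SN^{1/2}\subset\mathfrak SQ^{1/2}$. By Lemma 3,
$$
[L^0,\chi]a(K)\in Q^{1/2}\mathfrak SQ^{1/2},\qquad \chi a(K_\alpha)[L^0,\Theta_\alpha]\in R^{-1}\mathfrak SQ^{1/2}.
$$
In $[\Phi(G),\chi a(K)]$, normal order the term $\chi a(K)a^*(G)$. Every term except the contraction then ends with an annihilation operator and lies in $\mathfrak SQ^{1/2}$. Since $1-\chi\le Q$, we get
$$
-[\Phi(G),\chi a(K)]\in K^*G+\mathfrak SQ^{1/2}+Q^{1/2}\mathfrak S .
$$
Here $K^*G^r\in R^{-1}\mathfrak S$, because $K$ creates a photon near $x$, $G^r$ creates one near $0$, and $|x|\ge R$. Finally,
$$
i[L,\chi S]\in i[Y,S]+Q^{1/2}\mathfrak S+R^{-1}\mathfrak S+\lambda\mathfrak S.
$$
Adding these contributions gives
$$
i[L,B]\in\lambda^2\sum j_\alpha\Theta_\alpha+\lambda\chi a(K')+R^{-1}\mathfrak Z+\lambda\mathfrak Z,\tag{8}
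$$
with bounds that depend on $\ell$ but not on $R$. In particular, $i[L,B_1]\in\mathfrak Z$.

**The term $\lambda\chi a(K')$.** For $x\in\operatorname{supp}\Theta_\alpha$ and $y$ in channel $\alpha$,
$$
\tau_\pm(y)\ge\gamma|x|/3-2|y-x| .
$$
By (4), $w\ge1/16$ unless $|y-x|\ge\gamma R/6$. By (3) and the rapid decay of the kernel,
$$
\limsup_{R\to\infty}\|w^{-1/2}K'\|\le4\sum\|K'_\alpha\|\le C\ell^{-1/2}.
$$

Write $a(K')=K'^*\mathbf a$, where $(\mathbf a\psi)(y)=a_y\psi$. Let $\chi$ act on the particle and the remaining photons. Lemma 3(iv) gives $[\chi,K'^*]\mathbf a\in Q^{1/2}\mathfrak SQ^{1/2}$. Since $w\le2$, we also have $\|w^{1/2}\chi\mathbf a\psi\|\le3\|Q^{1/2}\psi\|$. Hence
$$
|\langle\psi,\lambda\chi a(K')\psi\rangle|\le\big(3\|w^{-1/2}K'\|+O(\lambda)\big)\langle\psi,Z\psi\rangle .
$$
Together with (7) and (8), this proves the lemma. ∎

### 5.2 The golden rule operator

Fix $\kappa_0\in[0,1]$. In §5.2 and §5.3, the objects $L^0$, $\xi_\beta$ and $\mathcal E$ are evaluated at $\kappa_0$. The operator $L$ has parameters $(\lambda,\kappa)$ near $(0,\kappa_0)$.

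On the one-photon sector, $L^0=\omega+\kappa_0\varepsilon(k)-\kappa_0\varepsilon(k+q)+\operatorname{ad}Y$. Let $s$ be either $s(y)$ or $s(y-x)$. Then $i[L^0,s]\ge1-v-c_0>0$, and all higher commutators are bounded. For rapid $\xi\in\mathcal K$, $r\geq0$ and $\pm t\ge0$, Lemma 2 gives
$$
\|1(\pm s\le c|t|-r)e^{-itL^0}G\xi\|\le C_m(1+|t|+r)^{-m}.\tag{9}
$$
In particular, $\|G^*e^{-itL^0}G\xi\|$ decreases rapidly in $t$.

Let $1_a$ be the projection onto $\mathcal K_a=\ker(\operatorname{ad}Y-a)$. For rapid $\xi\in\mathcal K_a$, define
$$
\Lambda_\pm\xi=\int_0^\infty1_aG^*e^{\mp it(L^0-a)}G\xi\,dt,\qquad\Lambda=\Lambda_++\Lambda_- .
$$
With $k'=k-\omega\sigma$, we have
$$
\begin{aligned}
\langle\xi,\Lambda\xi\rangle=2\pi\sum_{e_1,e_2}\int &J(\omega)\,\delta\big(\omega+\kappa_0\varepsilon(k')-\kappa_0\varepsilon(k)+e_1-e_2-a\big)\\
&\times\big|\big(W\xi(k)-e^{-\beta\omega/2}\xi(k')W\big)_{e_1e_2}\big|^2\,dk\,d\omega\,d\sigma .
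\end{aligned}\tag{10}
$$
The $\omega$-derivative of the argument of $\delta$ is at least $1-v$, whether $k$ or $k'$ is held fixed. So $\Lambda$ extends to a bounded nonnegative operator on $\mathcal K=\bigoplus_a\mathcal K_a$, and (10) holds on all of $\mathcal K_a$.

For $a=0$, the matrix $\xi(k)$ is diagonal. The substitution $(k,k',e_1,e_2,\omega)\mapsto(k',k,e_2,e_1,-\omega)$ shows that $\langle G\xi,e^{-itL^0}G\xi\rangle$ is even in $t$. Hence
$$
\Lambda_\pm=\Lambda/2\quad\text{on }\mathcal K_0 .
$$
Moreover, (10) shows that $\frac12\langle f\xi_\beta,\Lambda f\xi_\beta\rangle$ is the Dirichlet form of the Boltzmann process, evaluated at $f=f(k,e)$.

**Lemma 6.** $\ker\Lambda=\mathbb C\xi_\beta$.

*Proof.* Let $\xi\in\mathcal K_a$ satisfy $\Lambda\xi=0$.

Suppose $a\ne0$. Write $\xi=\sum_ef_e(k)|e\rangle\langle e-a|$, with $f_e=0$ when $e-a$ is not an eigenvalue. At least one $f_e$ vanishes for this reason. If $\{e,e'\}$ is an edge and $f_{e'}=0$, the entry $(e',e-a)$ in (10) forces $f_e=0$. Connectedness gives $\xi=0$.

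Suppose $a=0$, and write $\xi=f\xi_\beta$. For each edge, $f(k,e)=f(k',e')$ almost everywhere on the hypersurface
$$
\operatorname{sgn}(e-e')|k-k'|+E(k',e')-E(k,e)=0
$$
in $\mathbb R^{2d}$. This hypersurface is smoothly parametrized by $(k,\sigma)$, and also by $(k',\sigma)$.

The $k$-gradient of its defining function is $\mathbf n=\sigma-\kappa_0\nabla\varepsilon(k)$. The vector fields $\mathbf n_i\partial_{k_j}-\mathbf n_j\partial_{k_i}$, taken at fixed $k'$, are tangent to the hypersurface and annihilate functions of $k'$. Thus
$$
\mathbf n_i\,\partial_jf(k,e)=\mathbf n_j\,\partial_if(k,e)
$$
as distributions in $(k,\sigma)$. Given $j$, choose $i\ne j$, multiply by $\sigma_i$ and integrate over the sphere. This gives $\partial_jf(\cdot,e)=0$. By connectedness, $f$ is constant. Conversely, constants have zero Dirichlet form. ∎

**Lemma 7.** *Let $\xi\in\mathcal K_a$ be rapid and let $\delta>0$. There are rapid one-photon vectors $\xi_1^\pm$ and rapid vectors $\xi_2^\pm\in\mathcal K$, independent of $(\lambda,\kappa)$, such that $\xi^\pm=\xi+\lambda\xi_1^\pm+\lambda^2\xi_2^\pm$ satisfies*
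$$
i(L-a)\xi^\pm=\pm\lambda^2\Lambda_\pm\xi+r^\pm,\qquad\|Z_\pm^{-1/2}r^\pm\|\le\delta|\lambda|,
$$
*for $(\lambda,\kappa)$ near $(0,\kappa_0)$.*

*Proof.* Take $\zeta\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put
$$
\xi_1^\pm=-i\int_0^{\pm\infty}\zeta(t/\ell)e^{-it(L^0-a)}G\xi\,dt,\qquad\xi_2^\pm=-(\operatorname{ad}Y-a)^{-1}(1-1_a)G^*\xi_1^\pm .
$$
Integration by parts gives $(L^0-a)\xi_1^\pm=-G\xi-z_\ell^\pm$, where
$$
z_\ell^\pm=\ell^{-1}\int_0^{\pm\infty}\zeta'(t/\ell)e^{-it(L^0-a)}G\xi\,dt .
$$
Since $\langle G\xi,e^{-itL^0}G\xi\rangle$ is integrable, $\|z_\ell^\pm\|^2=O(1/\ell)$.

On the one-photon sector, $Q_\pm^{-1/2}\le C+C\sum_s\max(\mp s,0)^2$, where $s$ runs over $s(y)$ and $s(y-x)$. Hence (9) gives $\|Q_\pm^{-1/2}z_\ell^\pm\|\to0$ as $\ell\to\infty$. Also, $i1_aG^*\xi_1^\pm\to\pm\Lambda_\pm\xi$.

Fix $\ell$ so large that these two errors contribute at most $\delta|\lambda|/2$. The other terms of $r^\pm$ are rapid vectors in $\mathcal K^\perp$, with coefficients $O(\lambda^2+|\lambda||\kappa-\kappa_0|)$. ∎

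### 5.3 Bounded separation

**Lemma 8.** *For all $R,\delta>0$ there is a self-adjoint $B_2\in\lambda\mathfrak S$ such that $i[L,B_2]\in\mathfrak Z$ and, for $(\lambda,\kappa)$ near $(0,\kappa_0)$,*
$$
i[L,B_2]\ge\lambda^2\big(1_{|X|\le3R}-|\xi_\beta\rangle\langle\xi_\beta|\big)-\delta Z .
$$

*Proof.* The space $1_{|X|\le3R}\mathcal K+\mathbb C\xi_\beta$ has an orthonormal basis $\xi_\beta,f_1,\dots,f_n$, with $f_j\in\mathcal K_{a_j}$ rapid. By (3),
$$
1_{|X|\le3R}\le|\xi_\beta\rangle\langle\xi_\beta|+\sum_j|f_j\rangle\langle f_j|+C_RQ .\tag{11}
$$

Let $\delta'>0$. By Lemma 6, there are rapid $\hat f_j\in\mathcal K_{a_j}$ with $\|\Lambda\hat f_j-f_j\|\le\delta'$. Apply Lemma 7 with tolerance $\delta'$, and put
$$
\psi_j=\hat f_j^+-\hat f_j^-,\qquad B_2=\operatorname{Re}\sum_j|\psi_j\rangle\langle f_j|\in\lambda\mathfrak S .
$$
Then
$$
i[L,B_2]=\operatorname{Re}\sum_j\Big(|i(L-a_j)\psi_j\rangle\langle f_j|+|\psi_j\rangle\langle i\lambda Gf_j|\Big).
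$$
Both $\psi_j$ and $(L-a_j)\psi_j$ are $\lambda$ times a rapid one-photon vector, plus a rapid term $O(\lambda^2)$. So the first term lies in $\mathfrak Z$ and the second in $\lambda\mathfrak Z$.

By Lemma 7, the first term differs from $\lambda^2|f_j\rangle\langle f_j|$ by a form bounded by $3\delta'Z$. Take $\delta'=\delta/(6n)$ and use (11). ∎

## 6. Proof of the theorem

By compactness of $[0,1]$, it suffices to work with $(\lambda,\kappa)$ near $(0,\kappa_0)$ for each fixed $\kappa_0$.

### 6.1 Decay of correlations

Let $\Pi=1-|\Xi\rangle\langle\Xi|$ and $\bar L_p=\Pi(L+\Delta_p)\Pi$.

**Proposition 9.** *There is $c>0$ such that, uniformly for $(\lambda,\kappa)$ near $(0,\kappa_0)$ and $|p|\le c\lambda^2$,*
$$
|\langle\psi',e^{it\bar L_p}\Pi\psi\rangle|\le C_m\langle\lambda^2t\rangle^{-m}\|\mathcal R^m\psi'\|\|\mathcal R^m\psi\| .\tag{12}
$$

*Proof.* Take $\delta=c_0/(8C_0)$ in Lemmas 5 and 8, and put $A=A_0+2C_0(B_1+B_2)$. Together with Lemma 4, these lemmas give $M:=i[L,A]\in\mathfrak Z$ and
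$$
M\ge\tfrac12c_0Z-2C_0\lambda^2|\xi_\beta\rangle\langle\xi_\beta| .
$$
By Lemma 1, $\|\Pi\xi_\beta\|\to0$. Hence $\Pi M\Pi\ge\frac14c_0\Pi Z\Pi$.

Lemma 1 also shows that $A_0\Xi$ and $Z^{1/2}\Xi$ are rapid and $O(\lambda)$. Therefore $\bar A=\Pi A\Pi$ lies in $A_0+\lambda\mathfrak S$, and $\Pi\mathfrak Z\Pi\subset\mathfrak Z$. It follows that $i[L,\bar A]=\Pi M\Pi$ and all its iterated commutators with $\bar A$ lie in $\mathfrak Z$.

The iterated commutators of $\Pi\Delta_p\Pi$ with $\bar A$ are $O(|p|)$. For small $c$, Lemma 2 thus applies to $(\bar L_p,\bar A)$ on $\operatorname{Ran}\Pi$, with $\mu=c_0\lambda^2/8$ and uniform constants $C_k$. Finally, $\|\langle\bar A\rangle^m\Pi\psi\|\le C_m\|\mathcal R^m\psi\|$. ∎

### 6.2 The diffusion matrix

The vector $\Xi_\upsilon=\upsilon\cdot\nabla\varepsilon(P)\Xi$ is rapid and orthogonal to $\Xi$. By (12), the Green–Kubo formula
$$
\upsilon\cdot D\upsilon=\kappa^2\int_{\mathbb R}C_\upsilon(t)\,dt,\qquad C_\upsilon(t)=\langle\Xi_\upsilon,e^{-itL}\Xi_\upsilon\rangle,
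$$
defines a real symmetric matrix. Also by (12), for $z>0$,
$$
\lambda^2\Big|\int_0^\infty(1-e^{-\lambda^2zt})C_\upsilon(t)\,dt\Big|\le Cz .\tag{13}
$$

Let $\xi=\upsilon\cdot\nabla\varepsilon(P)\xi_\beta\in\mathcal K_0$, evaluated at $\kappa_0$, and put $\Psi=\lambda^2(\lambda^2z+iL)^{-1}\xi$. Then $\|\Psi\|\le\|\xi\|/z$. Since $T_-\ge0$ and $T_-\xi=0$, Lemma 4 gives
$$
c_0\int_0^t\|Z_-^{1/2}e^{-isL}\xi\|^2ds\le C_0\lambda^2t\|\xi\|^2 .
$$
Hence $\|Z_-^{1/2}\Psi\|\le C|\lambda|/z$.

Let $f\in\mathcal K_0$ be rapid. Test the equation $(z+i\lambda^{-2}L)\Psi=\xi$ against the vector $f^-$ of Lemma 7. For fixed $z$, this gives
$$
\limsup\big|\langle(z+\Lambda/2)f,\Psi\rangle-\langle f,\xi\rangle\big|\le C\delta/z
$$
as $(\lambda,\kappa)\to(0,\kappa_0)$. Here $\delta$ is arbitrary, and the vectors $(z+\Lambda/2)f$ are dense in $\mathcal K_0$. Since $\Xi_\upsilon\to\xi$, we conclude that
$$
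\lambda^2\int_0^\infty e^{-\lambda^2zt}C_\upsilon(t)\,dt\longrightarrow\langle\xi,(z+\Lambda/2)^{-1}\xi\rangle .
$$

By (13), the right side has a finite limit as $z\downarrow0$, and the two limits commute. That limit is $\frac12\upsilon\cdot D_B(\kappa_0)\upsilon$. It is at least $2\|\xi\|^2/\|\Lambda\|$, which is positive for $\upsilon\ne0$ by (A1). This proves (b) and the positivity of $D$.

From now on, $\lambda$ and $\kappa$ are fixed.

### 6.3 The central limit theorem in the state $\Xi$

Put
$$
c_p(t)=\langle\Xi,e^{it(L+\Delta_p)}\Xi\rangle,\quad m_p=\langle\Xi,\Delta_p\Xi\rangle,\quad\psi_p=\Pi\Delta_p\Xi,\quad k_p(t)=\langle\psi_p,e^{it\bar L_p}\psi_p\rangle .
$$
We argue as in Davies' weak coupling limit [Da], with $p$ as the small parameter. Duhamel's formula gives
$$
e^{it(L+\Delta_p)}\Xi=c_p(t)\Xi+i\int_0^te^{i(t-s)\bar L_p}\psi_p\,c_p(s)\,ds,\tag{14}
$$
$$
\dot c_p(t)=im_pc_p(t)-\int_0^tk_p(t-s)c_p(s)\,ds .\tag{15}
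$$

We have $m_p=O(|p|^2)$, and (12) gives $|k_p(t)|\le C|p|^2\langle t\rangle^{-3}$. So $|\dot c_p|\le C|p|^2$, and (15) becomes
$$
\dot c_p=-\Sigma_pc_p+O\big(|p|^4+|p|^2\langle t\rangle^{-2}\big),\qquad\Sigma_p=-im_p+\int_0^\infty k_p(t)\,dt .
$$
By dominated convergence, $\Sigma_p=\Sigma(p)+o(|p|^2)$, where $\Sigma$ is a quadratic form with $\operatorname{Re}\Sigma(p)=\frac12p\cdot Dp$. Hence $c_p(t)\to e^{-\Sigma(\upsilon)}$ when $t\to\infty$ and $p\sqrt t\to\upsilon$.

Tested against a rapid vector, the integral in (14) is $O(|p|)$. By (2),
$$
e^{ip\cdot X(t)}\Xi\longrightarrow e^{-\Sigma(\upsilon)}\Xi\quad\text{weakly, as }t\to\infty,\ p\sqrt t\to\upsilon .\tag{16}
$$
The function $e^{-\Sigma}$ is even and is a limit of characteristic functions, so it is real. Thus $\Sigma(\upsilon)=\frac12\upsilon\cdot D\upsilon$.

### 6.4 Product initial states

Let $O_t=e^{i\upsilon\cdot X/\sqrt t}-e^{-\upsilon\cdot D\upsilon/2}$. For $\psi\in\mathcal H$, consider
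$$
F_t(z)=\langle\psi,e^{itH}O_te^{-itH}e^{-zH}\Xi_0\rangle,\qquad0\le\operatorname{Re}z\le\beta/2 .
$$
These functions are analytic inside the strip. They are uniformly bounded and equicontinuous on its closure.

Applying (16) at time $t+\tau$ shows that $F_t(\beta/2+i\tau)\to0$ for each real $\tau$. Every subsequential limit therefore vanishes on a boundary line, and hence vanishes identically. So $F_t(0)\to0$.

Take the columns of $\Xi_0$ and translate them by $e^{-ix\cdot P^r}$. This translation commutes with $H$ and changes $O_t$ by $o(1)$ in norm. Thus $e^{itH}O_te^{-itH}$, applied to any vector $|x\rangle\otimes|e\rangle\otimes\Omega$, tends weakly to zero. Hence $\operatorname{Tr}\rho_tO_t\to0$ for every $\rho$, which proves (a).

By (2) and (12), $f(P)(t)\Xi\to\langle\Xi,f(P)\Xi\rangle\Xi$ weakly. The same argument with $O_t=f(P)-\langle\Xi,f(P)\Xi\rangle$, together with Lemma 1, proves (d).

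### 6.5 Moments

Consider the kernels $k_p(t)$ and $\langle e^{-ip\cdot X}\Xi,e^{it\bar L_p}\psi_p\rangle$. On a small ball in $p$ they decrease rapidly in $t$, by (12). Their $p$-derivatives of order $j$ are $O(\langle t\rangle^j)$, by Duhamel's formula. The interpolation inequality $\|f\|_{C^j}^2\le C\|f\|_{C^0}\|f\|_{C^{2j}}$ then shows that all their $p$-derivatives decrease rapidly in $t$.

Both $m_p$ and $k_p$ vanish to second order at $p=0$. Differentiating (15) and using induction, we find that the derivatives of $c_p(t)$ of order $j$ at $p=0$ are $O(\langle t\rangle^{j/2})$. By (14) and (2), the same holds for $\langle\Xi,e^{ip\cdot X(t)}\Xi\rangle$, for both signs of $t$. Chebyshev's inequality gives, for all $m$,
$$
\|1(|X(t)|\ge r)\Xi\|\le C_m\big(\langle t\rangle^{1/2}/r\big)^m .
$$

Under the hypothesis of (c), the function $e^{z^2}1(|X(t)|\ge r)e^{-zH}\Xi_0$ is analytic and uniformly bounded on the strip $-b\le\operatorname{Re}z\le\beta/2$. At $z=\beta/2+i\tau$, its norm is at most $C_me^{-\tau^2}(\langle t+\tau\rangle^{1/2}/r)^m$. The three-lines theorem gives
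$$
\|1(|X(t)|\ge r)\Xi_0\|\le C_m\big(\langle t\rangle^{1/2}/r\big)^{mb/(b+\beta/2)} .
$$
Since $m$ is arbitrary, $\||X(t)|^j\Xi_0\|\le C_j\langle t\rangle^{j/2}$ for all $j$. By translation invariance and the triangle inequality,
$$
\big(\mathbb E|X_t|^{2j}\big)^{1/2}\le C_j\sum_x\mathbb P(X_0=x)^{1/2}\big(|x|^j+\langle t\rangle^{j/2}\big)\le C_j'\langle t\rangle^{j/2}.
$$
All powers of $X_t/\sqrt t$ are therefore uniformly integrable, and (c) follows from (a). ∎

## Appendix: the hypotheses of [DF] imply ours

Write the kinetic energy of [DF] as $\lambda^2\varepsilon_{DF}=\kappa\varepsilon$, with $\varepsilon=c\,\varepsilon_{DF}$ and $\kappa=\lambda^2/c$. For small fixed $c$, (A1) holds. Their golden rule condition then gives (A3), by continuity of $J$.

In [DF], $J$ is analytic in a strip and uniformly integrable on horizontal lines. It is therefore bounded on a smaller closed strip. Its zeros are symmetric under conjugation, and its real zeros have even order.

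Let $B$ be the Blaschke product of that strip formed from the zeros in the upper half and half of each real zero. Put $B^\#(\omega)=\overline{B(\bar\omega)}$. Then $J/(BB^\#)$ is bounded, has no zeros inside the strip, and is positive on $\mathbb R$. Set
$$
g=B\sqrt{J/(BB^\#)},\qquad\text{so that}\qquad\tilde g=B\sqrt{J(-\,\cdot)/(BB^\#)} .
$$
On $\mathbb R$ we have $|g|^2=J$. Both $g$ and $\tilde g$ are bounded and analytic with square-integrable boundary values, so they lie in the Hardy space $H^2$ of the strip. Cauchy's formula gives (A2).
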